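# CUTOFF FOR CRESTED EXCLUSION PROCESSES ON ARBITRARY GRAPHS

Claude

*Autonomous unpublished manuscript*

We study exclusion processes with several species of particles, possibly carrying internal states, on an arbitrary weighted graph or on a hypergraph with edges of bounded size. Assuming only that the densities are bounded away from zero, we prove that convergence to equilibrium takes place, from every initial configuration, within a window of the order of the relaxation time. Thus cutoff is equivalent to the product condition, and the spectral upper bound of Diaconis and Shahshahani always gives the total variation mixing time up to this window.

The proof uses neither negative dependence nor any symmetry of the graph. It rests on a smoothing inequality for Markov chains on homogeneous spaces. As a particular case, cutoff holds for any fixed number of species on all bounded-degree graphs, all regular graphs and all vertex-transitive weighted graphs.

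## 1. Introduction

This work originates in the paper [11] of D'Angeli and Donno. There the Ehrenfest, Bernoulli–Laplace and exclusion models are presented together, and products of Markov chains generalizing them are diagonalized by linear algebra. The purpose of such a spectral analysis, in the program of Diaconis [13, 7], is to determine the rate of convergence and to decide whether there is a cutoff.

The second crested product of [11] moves labeled particles on a complete graph. One may ask what remains true on an arbitrary weighted graph, where no diagonalization is available. Is there still a cutoff? Does the spectral bound still locate it?

For two species, that is, for particles and holes, Hermon, Kozma and Salez [15] recently obtained a cutoff theorem on general graphs. It followed the theorem of Salez [22] for systems with reservoirs, and results on tori such as [8]. We claim no novelty for cutoff of the ordinary two-species process on graphs.

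The two-species process has a special tool, the negative dependence theory of Borcea, Brändén and Liggett [3], which does not apply to three or more species. For these, to our knowledge, cutoff was known only in particular geometries, usually through the interchange process. Examples are the complete graph [23], the segment [16, 24] and the cycle [12]. On hypergraphs, bounds on the order of the mixing time are given in [9].

In Section 4 we define the *crested exclusion process*, which allows many species, internal states and hyperedges, and we answer both questions for it. Theorem 4.2 says that once the total variation distance has moved away from 1, a bounded number of relaxation times brings the law close to equilibrium in $L^2$.

The main new ingredient is proved in Section 5, for a general homogeneous space. A suitable invariant operator converts a bound on the Hellinger affinity of the law at time $t$ into an $L^2$ bound. We construct such an operator in Section 6. In Section 7 we show that its effect can be reproduced by letting the process run a little longer. Section 8 treats particular families of graphs.

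## 2. Basic examples and motivations

### 2.1. Classical models

2.1.1. *The exclusion model.* Some vertices of a weighted graph are occupied by identical particles. Each edge has a Poisson clock, and when it rings the contents of its endpoints are exchanged.

2.1.2. *The Bernoulli–Laplace model.* This is the exclusion model on the complete graph, whose cutoff was found in [14]. With $m$ urns, the urn containing a ball plays the role of its species, and we get a process with $m$ species [23].

2.1.3. *The Ehrenfest model.* Each ball changes urn independently of the others. Below, this mechanism governs the internal states of the particles.

### 2.2. Generalizations

2.2.1. *Cards with suits.* A card lies on each vertex of a graph, and neighboring cards are swapped at arbitrary rates. We observe only the suits. More generally, a clock may be attached to a small set of vertices, whose cards are then shuffled uniformly.

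2.2.2. *Insects on a graph.* Each of $h$ insects occupies a different vertex and has an internal position in a set $Y$, for instance the leaves of a rooted tree. The configurations form the space $\Theta_h$ of the second crested product. We let the insects move by exchanges along the edges of any graph, while their internal positions follow a symmetric chain. Unlike in [11], an insect keeps its internal position when it jumps, and two insects can trade places.

### 2.3. Motivations

In all these examples a wreath product acts transitively on the configurations, but the dynamics is not invariant under it. Harmonic analysis is nevertheless useful, because the steps of the chain are elements of the group. They therefore commute with every invariant operator.

We use an invariant operator that keeps some coordinates and redraws the others uniformly, in the manner of the nested product of [11]. Its eigenvalues are easy to estimate. They control the mixing window of all the asymmetric chains at once.

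## 3. Preliminaries

Let $\Theta$ be a finite set with uniform measure $\pi$. Norms and scalar products in $L(\Theta)=\{h:\Theta\to\mathbb C\}$ are taken with respect to $\pi$. Let $\mathcal L$ be a symmetric irreducible generator, let $P_t=e^{t\mathcal L}$, and let $t_{\rm rel}$ be the inverse of its spectral gap.

For $\eta\in\Theta$, let $f_t=P_t(\eta,\cdot)/\pi$ and set
$$d_\eta(t)=\tfrac12\mathbb E_\pi|f_t-1|,\qquad \chi^2_\eta(t)=\|f_t\|^2-1=|\Theta|\,P_{2t}(\eta,\eta)-1 .$$
The second quantity is the one computed by spectral analysis. We have
$$2d_\eta(t)\le\sqrt{\chi_\eta^2(t)},\qquad \chi^2_\eta(t+s)\le e^{-2s/t_{\rm rel}}\chi_\eta^2(t). \tag{1}$$
The Hellinger affinity $\operatorname{Aff}(f)=\mathbb E_\pi\sqrt f$ satisfies
$$\operatorname{Aff}(f_t)\ge \mathbb E_\pi\min(f_t,1)=1-d_\eta(t). \tag{2}$$

DEFINITION 3.1. Set
$$t_\eta(\varepsilon)=\inf\{t:d_\eta(t)\le\varepsilon\},\qquad t^*_\eta=\inf\{t:\chi_\eta^2(t)\le1\}.$$
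Let $t_{\rm mix}(\varepsilon)$ and $t^*$ be their maxima over $\eta$. A sequence of chains has *cutoff* if $t_{\rm mix}(1-\varepsilon)/t_{\rm mix}(\varepsilon)\to1$ for all $0<\varepsilon<1/2$. It satisfies the *product condition* if $t_{\rm mix}(1/4)/t_{\rm rel}\to\infty$.

Cutoff implies the product condition, because $t_{\rm mix}(\varepsilon)\ge t_{\rm rel}\log(1/2\varepsilon)$. Peres proposed that the converse should hold for natural chains, although it fails in general [17].

For a partition $\nu=(\nu_1\ge\nu_2\ge\cdots)$ of $n$, let $S^\nu$ be the corresponding irreducible module of the symmetric group. We use the following classical facts.

- **(R1)** The dimension of $S^\nu$ is the number $\operatorname{st}(\nu)$ of standard tableaux of shape $\nu$. The vectors fixed by $\operatorname{Sym}(r)$ form a space whose dimension $\operatorname{st}_r(\nu)$ counts the tableaux with $1,\dots,r$ in the first row. If $S^\nu$ occurs in a restriction of $S^{\nu'}$, then $\nu\subseteq\nu'$.
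- **(R2)** The sum of all transpositions acts on $S^\nu$ as the sum of the contents of $\nu$. This sum is at most $\sum_i\binom{\nu_i}2\le n(\nu_1-1)/2$.
- **(R3)** The module $S^\nu$ occurs in $(\mathbb C^M)^{\otimes n}$ exactly when $\nu$ has at most $M$ rows. It is then realized by the highest weight vectors of weight $\nu$ for $\mathfrak{gl}_M$.

We also need the octopus inequality of Caputo, Liggett and Richthammer [5].

PROPOSITION 3.2. *Fix $z\in V$ and weights $w_x\ge0$, $x\ne z$, with sum $W>0$. In every unitary representation of $\operatorname{Sym}(V)$,*
$$\sum_{x\ne z}w_x\,(1-(zx))\ \ge\ \frac1{2W}\sum_{x,y\neq z}w_xw_y\,(1-(xy)),$$
*where $(xx)$ denotes the identity.*

## 4. The crested exclusion process

Let $V$ be a set of $n$ sites. Give a weight $\alpha_B\ge0$ to each subset $B\subseteq V$ with $2\le|B|\le\ell$, and suppose that the resulting hypergraph is connected. Weighted graphs correspond to $\ell=2$. For $x\neq y$ put
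$$c(x,y)=\sum_{B\supseteq\{x,y\}}\frac{\alpha_B}{|B|}.$$
Let $p_t$ be the semigroup of the random walk on $V$ with rates $c$, and let $\gamma_V$ be its spectral gap.

Fix $m\ge2$ species. The species $a$ has $\kappa_a\ge1$ particles, with $\sum_a\kappa_a=n$. Its internal states form a finite set $Y_a$, carrying an irreducible chain with symmetric rates $q(y,y')$ and spectral gap $\gamma_a$. We set $\gamma_a=\infty$ if $|Y_a|=1$. Holes are regarded as a species. Put $Y=\coprod_aY_a$ and
$$\Theta=\{\eta\in Y^V:\ |\{x:\eta_x\in Y_a\}|=\kappa_a\ \text{ for all }a\}.$$

DEFINITION 4.1. The crested exclusion process is the following chain on $\Theta$. At rate $\alpha_B$, the letters in $B$ are permuted uniformly at random. Independently, the letter at each site changes from $y$ to $y'$, within the same $Y_a$, at rate $q(y,y')$.

The group
$$G=\Gamma\wr\operatorname{Sym}(V),\qquad \Gamma=\prod_a\operatorname{Sym}(Y_a),$$
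acts transitively on $\Theta$. For a subgroup $K\le G$, let $J_Kh(\eta)=|K|^{-1}\sum_{g\in K}h(g\eta)$. The generator is
$$\mathcal L=\sum_B\alpha_B\,(J_{\operatorname{Sym}(B)}-I)+\sum_{x\in V}\sum_{\{y,y'\}}2q(y,y')\,(J_{K(x,y,y')}-I), \tag{4}$$
where $K(x,y,y')$ is generated by the transposition of $y$ and $y'$ at the site $x$.

Three parameters will appear:
$$M=|Y|,\qquad \rho=\min_a\frac{\kappa_a}{n|Y_a|},\qquad \gamma=\min(\gamma_V,\gamma_1,\dots,\gamma_m).$$
Here $\rho$ is the smallest equilibrium probability of a letter at a site, so that $2\le M\le1/\rho$.

THEOREM 4.2. *Set*
$$w=\frac{4\ell}{\gamma}\,\log(4M)\,\log\frac{20\ell}{\rho}.$$
*Then $1/\gamma\le t_{\rm rel}\le w$ and, for every $\eta\in\Theta$ and $t\ge0$,*
$$1+\chi_\eta^2(t+w)\le\frac1{(1-d_\eta(t))^2}. \tag{5}$$
*Consequently, for $0<\varepsilon\le1/2$,*
$$t^*_\eta-w-t_{\rm rel}\log\frac1\varepsilon\ \le\ t_\eta(1-\varepsilon)\ \le\ t_\eta(\varepsilon)\ \le\ t_\eta^*+t_{\rm rel}\log\frac1\varepsilon . \tag{6}$$

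The theorem is proved at the end of Section 7. If $\ell$ and $1/\rho$ are bounded, then $w=O(t_{\rm rel})$. Taking the maximum over $\eta$ in (6) gives the following characterization.

COROLLARY 4.3. *Consider any sequence of crested exclusion processes with $\ell$ and $1/\rho$ bounded. Then $t_{\rm mix}(\varepsilon)=t^*+O(t_{\rm rel})$ for every fixed $\varepsilon\in(0,1)$. In particular, cutoff holds if and only if the product condition holds.*

The constants do not depend on the graph or on the rates. The estimate (6) also gives cutoff from any prescribed sequence of initial configurations with $t_\eta^*/t_{\rm rel}\to\infty$.

## 5. A smoothing inequality on homogeneous spaces

In this section $G$ is any finite group acting transitively on a set $\Theta$, and
$$\mathcal L=\sum_{K\le G}c_K\,(J_K-I),\qquad c_K\ge0.$$
No invariance of the rates $c_K$ is assumed.

DEFINITION 5.1. A symmetric stochastic matrix $T$ on $\Theta$ with positive entries is a *smoothing operator* for $\mathcal L$ if:

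1. $T(g\eta,g\xi)=T(\eta,\xi)$ for all $g\in G$;
2. $T(\eta,g\xi)\le\frac75T(\eta,\xi)$ whenever $g\in K$ and $c_K>0$.

By the first condition, $T$ commutes with $P_t$.

The next lemma is a reverse hypercontractive inequality in the sense of Borell [4] and of Mossel, Oleszkiewicz and Sen [19]. Here the reference measure is the law of the chain at time $t$, which need not be a product or an equilibrium measure. The proof is by monotonicity along the semigroup, a method used on the symmetric group in [6].

LEMMA 5.2. *If $T$ is a smoothing operator, then for every positive function $H$ and every $t\ge0$,*
$$P_t\Big(\frac1{T(H^2)}\Big)\le\frac1{(P_tTH)^2}.$$

PROOF. For $0\le u\le t$ put $H_u=P_uH$, $\Phi_u=T(H_u^2)$ and $\Psi(u)=P_{t-u}(1/\Phi_u)$. Jensen's inequality gives $\Psi(t)\le(P_tTH)^{-2}$. So it suffices to show that $\Psi$ is nondecreasing. We have
$$\Psi'(u)=P_{t-u}\Big[-\mathcal L\Big(\frac1{\Phi_u}\Big)-\frac{2T(H_u\mathcal LH_u)}{\Phi_u^2}\Big]. \tag{7}$$

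Fix $u$ and a point $\eta$, and omit $u$ from the notation. By the invariance of $T$,
$$\Phi_g:=\Phi(g\eta)=\sum_\xi T(\eta,\xi)H(g\xi)^2=\sum_\xi T(\eta,g^{-1}\xi)H(\xi)^2 .$$
Write $\Phi=\Phi(\eta)$ and
$$E_g=\sum_\xi T(\eta,\xi)\,(H(g\xi)-H(\xi))^2 .$$
Then
$$2\sum_\xi T(\eta,\xi)H(\xi)\,(H(g\xi)-H(\xi))=\Phi_g-\Phi-E_g .$$
Therefore the bracket in (7), evaluated at $\eta$, equals
$$\frac1{\Phi^2}\sum_K\frac{c_K}{|K|}\sum_{g\in K}\Big(E_g-\frac{(\Phi_g-\Phi)^2}{\Phi_g}\Big). \tag{8}$$

Fix $K$ with $c_K>0$ and $g\in K$, and put $\bar E=|K|^{-1}\sum_{h\in K}E_h$. The function $J_K(H^2)$ is invariant under $g$, so
$$\Phi_g-\Phi=\sum_\xi\big(T(\eta,g^{-1}\xi)-T(\eta,\xi)\big)\big(H(\xi)^2-J_K(H^2)(\xi)\big).$$
By the second condition of Definition 5.1, the first factor is at most $\frac25T(\eta,\xi)$ in absolute value. The same condition gives $\Phi_h\le\frac75\Phi_g$ for all $h\in K$, including the identity. The Cauchy–Schwarz inequality now yields
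$$\begin{aligned}|\Phi_g-\Phi|&\le\frac2{5|K|}\sum_{h\in K}\sum_\xi T(\eta,\xi)\,|H(h\xi)^2-H(\xi)^2|\\&\le\frac25\,\bar E^{1/2}\Big(\frac1{|K|}\sum_{h\in K}2(\Phi_h+\Phi)\Big)^{1/2}\le\frac25\Big(\frac{28}5\bar E\,\Phi_g\Big)^{1/2}.\end{aligned}$$
Hence $(\Phi_g-\Phi)^2/\Phi_g\le\frac{112}{125}\bar E$. Averaging over $g\in K$ shows that (8) is nonnegative. □

THEOREM 5.3. *Let $T$ be a smoothing operator and let $f_t=P_t(\eta,\cdot)/\pi$. Then*
$$\|Tf_t\|\le\frac1{\operatorname{Aff}(f_t)}.$$
*In particular, if $\|P_wh\|\le\|Th\|$ for all $h\in L(\Theta)$, then (5) holds.*

PROOF. Put $H=Tf_t$, which is positive, and $Z=\|H\|^2$. Since $T$ is symmetric,
$$P_tTH(\eta)=\langle f_t,TH\rangle=Z,\qquad \mathbb E_\pi T(H^2)=Z .$$
By the Cauchy–Schwarz inequality and Lemma 5.2,
$$\operatorname{Aff}(f_t)^2\le\mathbb E_\pi\Big[\frac{f_t}{T(H^2)}\Big]\;\mathbb E_\pi\big[T(H^2)\big]\le\frac1{Z^2}\cdot Z=\frac1Z.$$
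The last assertion follows from $f_{t+w}=P_wf_t$ and (2). □

REMARK 5.4. Suppose that $\Theta$ comes from a Gelfand pair, or that $T$ is central in the group algebra. Then $T$ acts by a scalar $\theta_U$ on each irreducible submodule $U$. The hypothesis of the last assertion reduces to the inequalities $\|P_w|_U\|\le|\theta_U|$.

REMARK 5.5. Pedrotti and Salez bound mixing windows through curvature [20], and through a Poincaré inequality for the law at time $t$ [21]. The idea of working relative to that law is theirs. Theorem 5.3 assumes neither curvature nor such a Poincaré inequality.

## 6. The reshuffling operator

We return to the setting of Section 4. For $S\subseteq V$ let $G_S=\Gamma\wr\operatorname{Sym}(V\setminus S)$. The operator $J_{G_S}$ keeps the configuration on $S$ and redraws the rest uniformly among the compatible configurations.

DEFINITION 6.1. Let $\tau=\rho n/(10\ell)$. Let $\beta_0,\dots,\beta_n$ be the probability vector proportional to $\tau^i/i!$. The reshuffling operator is
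$$T=\sum_{i=0}^n\beta_i\binom ni^{-1}\sum_{|S|=i}J_{G_S}.$$

It is symmetric and stochastic, has positive entries, and is given by a central element of the group algebra of $G$.

### 6.1. Smoothness

PROPOSITION 6.2. *If $\xi$ and $\xi'$ differ in at most $\ell$ sites, then $T(\eta,\xi')\le\frac75T(\eta,\xi)$. Hence $T$ is a smoothing operator for (4).*

PROOF. Suppose that $\eta$ has $s_a$ particles of species $a$ in $S$. The number of configurations agreeing with $\eta$ on $S$ is
$$(n-|S|)!\prod_a\frac{|Y_a|^{\kappa_a-s_a}}{(\kappa_a-s_a)!}.$$
Moreover, $\beta_i/\binom ni$ is proportional to $\tau^i(n-i)!$.

Put $\tau_a=\tau|Y_a|$ and $e_a=|\{x:\eta_x=\xi_x\in Y_a\}|$. Summing over the sets $S$ on which $\eta$ and $\xi$ agree, we get, up to a constant factor,
$$T(\eta,\xi)\propto\prod_aF_a(e_a),\qquad F_a(e)=\sum_{s=0}^e\binom es\tau_a^s\,(\kappa_a-s)!.$$

For $e<\kappa_a$, Pascal's rule gives
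$$\frac{F_a(e+1)}{F_a(e)}=1+\tau_a\,\mathbb E\frac1{\kappa_a-\sigma},$$
where $\mathbb P(\sigma=s)$ is proportional to the $s$th term of $F_a(e)$. The ratio of two consecutive terms is
$$\frac{\tau_a(e-s)}{(s+1)(\kappa_a-s)}\le\frac{\tau_a}{s+1}.$$
So $\sigma$ is stochastically dominated by a Poisson variable of mean $\tau_a$.

We have $\tau_a\le\kappa_a/(10\ell)\le\kappa_a/20$, and Chebyshev's inequality gives $\mathbb P(\sigma>\kappa_a/2)\le1/\kappa_a$. Since $\sigma\le\kappa_a-1$, it follows that $\mathbb E[1/(\kappa_a-\sigma)]\le3/\kappa_a$. Thus
$$1\le\frac{F_a(e+1)}{F_a(e)}\le1+\frac3{10\ell}.$$
Passing from $\xi$ to $\xi'$ creates at most $\ell$ new agreements with $\eta$. So $T$ increases by a factor of at most $e^{3/10}<7/5$. □

### 6.2. Eigenvalues

Decompose $L(\Theta)$ into an orthogonal sum of irreducible $G$-submodules, and let $U$ be one of them. Both $T$ and $\mathcal L$ preserve $U$.

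Let $\Pi_x$ be the average over the copy of $\Gamma$ at the site $x$. These are commuting projections, permuted by $G$. For $Z\subseteq V$, let $U_Z$ be the subspace of $U$ on which $\Pi_x=0$ for $x\in Z$ and $\Pi_x=I$ for $x\notin Z$.

By irreducibility, there is an integer $j$ such that
$$U=\bigoplus_{|Z|=j}U_Z .$$
Furthermore, $U$ is induced from $U_Z$, which is irreducible under $(\Gamma\wr\operatorname{Sym}(Z))\times(\Gamma\wr\operatorname{Sym}(V\setminus Z))$. The copies of $\Gamma$ outside $Z$ act trivially on $U_Z$. Therefore $U_Z\cong U'\otimes S^\nu$, where $U'$ is a module for the first factor and $\nu$ is a partition of $n-j$.

DEFINITION 6.3. The *level* of $U$ is $k=n-\nu_1$, with $\nu_1=0$ when $j=n$.

We have $k\ge j$, and $k=0$ only for the constants.

PROPOSITION 6.4. *On a submodule $U$ of level $k$, the operator $T$ acts as a scalar*
$$\theta_U\ge\Big(\frac\rho{20\ell}\Big)^k .$$

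PROOF. The case $k=0$ is clear, so let $k\ge1$. Since $T$ is central, $\theta_U$ is its normalized trace on $U$.

If $|S|=i$, the $G_S$-fixed vectors of $U$ are the $\operatorname{Sym}(V\setminus S)$-fixed vectors of the spaces $U_Z$ with $Z\subseteq S$. By (R1),
$$\theta_U=\sum_{i\ge j}\beta_i\,\frac{\binom ij}{\binom nj}\,\frac{\operatorname{st}_{n-i}(\nu)}{\operatorname{st}(\nu)}.$$

Let $\bar\nu$ be $\nu$ without its first row, so that $|\bar\nu|=k-j$. Choosing first the entries of $\bar\nu$ gives
$$\operatorname{st}(\nu)\le\binom{n-j}{k-j}\operatorname{st}(\bar\nu).$$
If $k\le i\le n-\nu_2$, the boxes of the first row beyond column $n-i$ have no boxes below them. Hence
$$\operatorname{st}_{n-i}(\nu)=\binom{i-j}{k-j}\operatorname{st}(\bar\nu).$$
For these $i$, the coefficient of $\beta_i$ is thus at least
$$\frac{\binom ik}{\binom nk}\ge\frac{i!}{(i-k)!\,n^k}.$$

Since $\beta_i\ge e^{-\tau}\tau^i/i!$, we obtain
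$$\theta_U\ge\Big(\frac\tau n\Big)^k\,\mathbb P\big(\operatorname{Poisson}(\tau)\le n-k-\nu_2\big).$$
Note that $n-k-\nu_2=\nu_1-\nu_2\ge0$ and $\tau\le n/40$. There are two cases.

- If $k\le n/4$, then $n-k-\nu_2\ge n/2$, and the probability is at least $1/2$ by Markov's inequality.
- If $k>n/4$, the probability is at least $e^{-\tau}\ge2^{-k}$.

In both cases $\theta_U\ge(\tau/2n)^k$. □

## 7. Spectral analysis of the process

We now show that $-\mathcal L$ grows linearly with the level. Put
$$\Delta=\sum_{\{x,y\}}c(x,y)\,(1-(xy)).$$

The method of this section is not new. Replacing a graph by its heat kernel through the octopus inequality is due to Alon and Kozma [2]. Comparisons at a multiple of the relaxation time appear in Alon [1], and lower bounds linear in the level are familiar from spin-wave theory [10]. We give a complete proof of the version that we need.

Fix a unit vector $v$ in a unitary representation of $\operatorname{Sym}(V)$. For a symmetric matrix $p$ on $V$, set
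$$D(x,y)=\langle v,(1-(xy))v\rangle,\qquad \mathcal E(p)=\sum_{x,y}p(x,y)D(x,y).$$

LEMMA 7.1. *For every $s>0$, we have $\mathcal E(p_s)\le2s\,\langle v,\Delta v\rangle$.*

PROOF. Let $p$ be symmetric and stochastic, and put $b_z=\sum_xp(z,x)D(z,x)$. Proposition 3.2 gives
$$\sum_{x,y\ne z}p(z,x)p(z,y)D(x,y)\le2(1-p(z,z))\,b_z .$$
The terms with $x=z$ or $y=z$ contribute a further $2p(z,z)b_z$. Summing over $z$, we get $\mathcal E(p^2)\le2\mathcal E(p)$.

Therefore $\mathcal E(p_s)\le2^r\mathcal E(p_{s/2^r})$ for every $r$. The right side tends to $2s\langle v,\Delta v\rangle$ as $r\to\infty$. □

PROPOSITION 7.2. *Let $\nu$ be a partition of $n$ with at most $M$ rows, and let $k=n-\nu_1$. On $S^\nu$,*
$$\Delta\ge\frac{\gamma_V\,k}{4\log(4M)} .$$

PROOF. Put $\delta=1/(4M)$ and $s=\log(4M)/\gamma_V$. Then $p_s(x,y)=1/n+R(x,y)$, where $0\le R\le\delta I$ as a quadratic form. By Lemma 7.1, it suffices to prove that $\mathcal E(p_s)\ge k/2$ for every unit vector $v\in S^\nu$.

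Using (R3), take $v\in(\mathbb C^M)^{\otimes n}$ to be a highest weight vector of weight $\nu$. Let $E_x^{ab}$ denote the matrix units acting on the factor $x$.

*Case $k\le n/2$.* For $a\ge2$ put $b_x^a=E_x^{1a}$, and let $N_x=\sum_{a\ge2}(b_x^a)^*b_x^a$. This is the projection onto the letters different from $1$ at $x$. The weight condition and the highest weight condition give
$$\sum_xN_xv=kv,\qquad\sum_xb_x^av=0 .$$

For $x\ne y$, restrict the nonnegative operator $1-(xy)$ to the invariant subspace on which exactly one of $x,y$ carries the letter $1$. This gives
$$1-(xy)\ \ge\ N_x+N_y-2N_xN_y-\sum_{a\ge2}\big((b_x^a)^*b_y^a+(b_y^a)^*b_x^a\big).$$
The inequality also holds for $x=y$, when its right side is $-2N_x$.

Any family of vectors $(u_x)$ satisfies
$$\sum_{x,y}p_s(x,y)\langle u_x,u_y\rangle\le\frac1n\Big\|\sum_xu_x\Big\|^2+\delta\sum_x\|u_x\|^2 .$$
Apply this to $u_x=N_xv$ and to $u_x=b_x^av$. Since $\delta\le1/8$, we find
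$$\mathcal E(p_s)\ge2k-2\Big(\frac{k^2}n+\delta k\Big)-2\delta k\ge\frac k2 .$$

*Case $k>n/2$.* The sum $\sum_{a,b}\langle E_x^{ab}v,E_y^{ab}v\rangle$ equals $\langle v,(xy)v\rangle$ for $x\ne y$, and equals $M$ for $x=y$. The diagonal of $R$ is nonnegative, so
$$\sum_{x,y}R(x,y)\langle v,(xy)v\rangle\le\sum_{a,b}\sum_{x,y}R(x,y)\langle E_x^{ab}v,E_y^{ab}v\rangle\le\delta Mn=\frac n4 .$$
By (R2), $\frac1n\sum_{x,y}\langle v,(xy)v\rangle\le\nu_1$. Hence
$$\mathcal E(p_s)\ge n-\nu_1-\frac n4\ge\frac k2 .\qquad\square$$

PROPOSITION 7.3. *On an irreducible $G$-submodule $U\subseteq L(\Theta)$ of level $k$,*
$$-\mathcal L\ge\frac{\gamma\,k}{4\ell\log(4M)} .$$

PROOF. Let $j$ and $\nu$ be as in Section 6.2. The internal dynamics contributes to $-\mathcal L$ at least $\gamma\sum_x(I-\Pi_x)$, which equals $\gamma j$ on $U$.

For $x,y\in B$ we have $1-(xy)\le2(I-J_{\operatorname{Sym}(B)})$. Summing over the pairs in $B$ and then over $B$ gives
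$$\Delta\le(\ell-1)\sum_B\alpha_B\,(I-J_{\operatorname{Sym}(B)}).$$
So the motion of the particles contributes at least $\Delta/\ell$.

Let $S^{\nu'}$ be a constituent of $U$ under $\operatorname{Sym}(V)$. By Frobenius reciprocity, its restriction to $\operatorname{Sym}(V\setminus Z)$ contains $S^\nu$. By (R1), we get $\nu\subseteq\nu'$, and therefore $n-\nu'_1\ge k-j$. Also $\nu'$ has at most $M$ rows, since $L(\Theta)\subseteq(\mathbb C^Y)^{\otimes V}$.

Proposition 7.2 now gives $\Delta\ge\gamma(k-j)/(4\log(4M))$ on $U$. Adding the two contributions proves the claim. □

PROOF OF THEOREM 4.2. Proposition 7.3 gives $t_{\rm rel}\le4\ell\log(4M)/\gamma\le w$.

For the lower bound on $t_{\rm rel}$, let $\varphi$ be an eigenfunction of the walk on $V$ for $\gamma_V$. When $|Y_a|\ge2$, let $u$ be an eigenfunction on $Y_a$ for $\gamma_a$, extended by zero. Then
$$\sum_x\varphi(x)\mathbf 1_{\{\eta_x\in Y_1\}}\qquad\text{and}\qquad\sum_xu(\eta_x) \tag{9}$$
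are eigenfunctions of $-\mathcal L$ with eigenvalues $\gamma_V$ and $\gamma_a$. Thus $t_{\rm rel}\ge1/\gamma$.

On a submodule $U$ of level $k$, Propositions 7.3 and 6.4 give
$$\|P_w|_U\|\le\exp\Big(-\frac{w\gamma k}{4\ell\log(4M)}\Big)=\Big(\frac\rho{20\ell}\Big)^k\le\theta_U .$$
Hence $\|P_wh\|\le\|Th\|$ for all $h$. By Proposition 6.2, Theorem 5.3 applies and yields (5).

Finally, take $t=t_\eta(1-\varepsilon)$ in (5). We get $\chi^2_\eta(t+w)\le\varepsilon^{-2}$, so (1) gives
$$t_\eta^*\le t+w+t_{\rm rel}\log\frac1\varepsilon .$$
This is the first inequality in (6). The second is clear, and the third follows from (1). □

## 8. Particular cases

### 8.1. Lower bounds

By Theorem 4.2, a sequence has cutoff as soon as $t^*/w\to\infty$. So we only need lower bounds on $\chi^2$. In this section, norms of functions on $V$ refer to the counting measure, and $r=\kappa_1/n\in[\rho,1-\rho]$.

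LEMMA 8.1. *The following assertions hold.*

1. *If $A=\{x:\eta_x\in Y_1\}$, then $\chi_\eta^2(t)\ge2\|p_t(\mathbf 1_A-r)\|_2^2$.*
2. *If $\varphi$ is real with sum zero, there is a set $A$ with $|A|=\kappa_1$ and $\langle\varphi,\mathbf 1_A\rangle\ge\rho\|\varphi\|_1/2$.*
3. *If $\gamma=\gamma_a$, there is $\eta$ with $\chi_\eta^2(t)\ge\rho n\,e^{-2\gamma t}$ for all $t$.*

PROOF. Every real $\psi$ with mean zero satisfies $(P_t\psi(\eta))^2\le\chi_\eta^2(t)\operatorname{Var}_\pi\psi$.

For the first assertion, take the first function in (9) with $\varphi=p_t(\mathbf 1_A-r)$. Then $P_t\psi(\eta)=\|\varphi\|_2^2$, and
$$\operatorname{Var}_\pi\psi=r(1-r)\frac n{n-1}\|\varphi\|_2^2\le\frac12\|\varphi\|_2^2 .$$

For the second, let $\bar s$ be the average of $\operatorname{sign}\varphi$. The function $r+\frac\rho2(\operatorname{sign}\varphi-\bar s)$ takes values in $[0,1]$ and has sum $\kappa_1$. So it is a convex combination of indicators of $\kappa_1$-subsets. Its scalar product with $\varphi$ is $\rho\|\varphi\|_1/2$.

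For the third, take the second function in (9), normalized so that $\max u=\max|u|=1$. Start all particles of species $a$ at a point where $u=1$. Then $P_t\psi(\eta)=\kappa_ae^{-\gamma t}$ and $\operatorname{Var}_\pi\psi\le\kappa_a$, while $\kappa_a\ge\rho n$. □

### 8.2. Graphs with comparable degrees

THEOREM 8.2. *Consider connected simple graphs with unit rates $c$ on the edges, with $n\to\infty$, and with a bounded ratio of maximal to minimal degree. If $1/\rho$ is bounded, the crested exclusion process has cutoff. In particular, this holds for all bounded-degree graphs and all regular graphs.*

PROOF. Since $w=O(1/\gamma)$, it suffices to show that $\max_\eta\chi^2_\eta(C/\gamma)\to\infty$ for every fixed $C$. We may pass to subsequences, and by Lemma 8.1(3) we may assume $\gamma=\gamma_V$. Let $d_{\min}$ and $d_{\max}$ be the extreme degrees.

Suppose first that $\gamma/d_{\min}$ is bounded below. Then $d_{\max}t$ is bounded at $t=C/\gamma$, and
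$$\|p_t(\mathbf 1_A-r)\|_2^2\ge e^{-4d_{\max}t}\,n\,r(1-r)\to\infty .$$
Lemma 8.1(1) gives the claim.

Suppose now that $\gamma/d_{\min}\to0$. Let $\varphi$ be a unit eigenfunction for $\gamma$, with $b=\varphi(x)=\|\varphi\|_\infty\le1$. The set $X=\{\varphi>b/2\}$ is a proper subset of $V$ with $|X|\le4/b^2$. Recall that $\gamma$ is the sum of the squared increments of $\varphi$ over the edges.

- If $|X|\le d_{\min}/2$, then $x$ has at least $d_{\min}/2$ neighbors outside $X$. So $\gamma\ge d_{\min}b^2/8$.
- Otherwise $d_{\min}<8/b^2$. A shortest path from $x$ to $V\setminus X$ has length at most $|X|$, so $\gamma\ge b^2/(4|X|)\ge b^4/16$.

In both cases $b^6\le128\gamma/d_{\min}\to0$. Thus $\|\varphi\|_1\ge1/b\to\infty$. Parts (1) and (2) of Lemma 8.1 give a configuration with
$$\chi_\eta^2(C/\gamma)\ge\tfrac12\rho^2e^{-2C}\|\varphi\|_1^2\to\infty .\qquad\square$$

### 8.3. Transitive spaces and the multi-insect

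On transitive spaces, the number of species may also grow.

THEOREM 8.3. *Suppose that the weighted hypergraphs are vertex-transitive, that $n\to\infty$, and that*
$$\ell\,\log(4M)\,\log(20\ell/\rho)=o(\log n).$$
*Then the crested exclusion process has cutoff.*

PROOF. We claim that
$$\max_\eta\chi_\eta^2(t)\ge\tfrac12\rho^2\sqrt n\,e^{-2\gamma t}.$$
This gives $t^*\ge(4\gamma)^{-1}\log(\rho^4n/4)$, and hence $t^*/w\to\infty$.

By Lemma 8.1(3), we may assume $\gamma=\gamma_V$. Let $\Pi$ be the projection onto the corresponding eigenspace in $L(V)$, and let $e$ be its rank. By transitivity, the diagonal entries of $\Pi$ are $e/n$.

If $e\le\sqrt n$, a unit eigenfunction satisfies $\|\varphi\|_\infty\le n^{-1/4}$, and so $\|\varphi\|_1\ge n^{1/4}$. Lemma 8.1(2) provides a set $A$ with $\|\Pi\mathbf 1_A\|_2^2\ge\rho^2\sqrt n/4$.

If $e>\sqrt n$, a uniform $\kappa_1$-subset $A$ satisfies
$$\mathbb E\|\Pi\mathbf 1_A\|_2^2=e\,r(1-r)\frac n{n-1}\ge\frac{\rho\sqrt n}2 ,$$
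so such a set exists again. Lemma 8.1(1) proves the claim. □

EXAMPLE 8.4. Let $V$ be the set of leaves of a spherically homogeneous rooted tree, with exchange rates depending arbitrarily on the ultrametric distance. Place on it a bounded number of species of insects, each with positive density and a bounded set of internal positions. By Theorem 8.3, this system has cutoff as $n\to\infty$, whatever the depth, the branching numbers and the rates.

REMARK 8.5. Neither hypothesis of Corollary 4.3 can be removed.

For the density, take a single particle, so that $\rho=1/n$ and the process is the random walk on the graph. On expanders without cutoff, such as those of Lubetzky and Sly [18], the window has order $t_{\rm rel}\log(1/\rho)$.

For the size of the hyperedges, take a sequence with cutoff and without internal states. Add the hyperedge $V$ at a rate $\alpha$ with $1/t_{\rm mix}\ll\alpha\ll1/t_{\rm rel}$, as in Pak's example [17]. This multiplies $d_\eta(t)$ by $e^{-\alpha t}$. The product condition is preserved and the cutoff is destroyed.

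REMARK 8.6. Theorem 4.2 identifies the mixing time with the spectral time $t^*$, but we do not express $t^*$ in terms of the one-particle walk. Our estimates also do not give cutoff for the interchange process, where $M=n$.
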